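\documentclass[a4paper,10pt]{article}
\usepackage{amsmath,amsthm,amssymb}

\numberwithin{equation}{section}

\newcommand{\ot}{\otimes}
\newcommand{\otm}{\otimes_{\max}}
\newcommand{\id}{{\rm id}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\KK}{{\rm KK}}
\newcommand{\EE}{{\rm E}}
\newcommand{\TT}{{\rm T}}
\newcommand{\HNN}{{\rm HNN}_{\max}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cO}{\mathcal{O}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
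\newtheorem{remark}[theorem]{Remark}

\begin{document}
\begin{center}
{\LARGE\bf The Cuntz--Germain conjecture for HNN extensions and amalgamated free products of $C^*$-algebras}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
\noindent We disprove the conjecture of Cuntz and Germain on the bivariant $K$-theory of full amalgamated free products: the six-term sequences fail in $KK$-theory for type I algebras and in $E$-theory for exact algebras. We show that they do hold in $E$-theory, for HNN extensions and amalgamated free products, whenever the inclusions are relatively weakly injective.
\end{abstract}

\section{Introduction}

Cuntz \cite{Cu82} computed the $K$-theory of a full amalgamated free product $P=A_1*_BA_2$ when $A_1$ and $A_2$ retract onto $B$, and he conjectured that the result holds in general. Germain \cite{Ge97a}, \cite{Ge97b} developed the bivariant form of the conjecture. It predicts, for every separable $C^*$-algebra $D$, six-term exact sequences
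\begin{gather}
\cdots\to\KK_n(D,B)\to\KK_n(D,A_1)\oplus\KK_n(D,A_2)\to\KK_n(D,P)\to\KK_{n-1}(D,B)\to\cdots,\label{cov}\\
\cdots\to\KK_n(P,D)\to\KK_n(A_1,D)\oplus\KK_n(A_2,D)\to\KK_n(B,D)\to\KK_{n-1}(P,D)\to\cdots.\label{contra}
\end{gather}
For groups acting on trees, such sequences are due to Pimsner \cite{Pi86}.

Germain proved the conjecture under assumptions of $K$-nuclearity, and Thomsen \cite{Th03} proved it for finite dimensional $B$. Thomsen also obtained the analogous sequences in $E$-theory when $B$ is nuclear or is the range of conditional expectations. His method relies on completely positive maps $A_k\to B$ which converge to the identity on $B$. Ueda \cite{Ue08} transferred the $K$-theory sequence to HNN extensions. Hasegawa \cite{Ha15} obtained \eqref{contra} for nuclear algebras with conditional expectations, and Fima and Germain \cite{FG20}, \cite{FG18} proved both sequences whenever conditional expectations exist. To our knowledge these are the most general published results, and no counterexample has appeared.

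Behind the work of Fima and Germain lies the argument of Julg and Valette \cite{JV84}, which Fima \cite{Fi13} adapted to prove that HNN extensions of amenable discrete quantum groups are $K$-amenable. His proof ends with the following move. Given a representation of a maximal HNN extension, he multiplies the stable letter by a path of unitaries which commute with $B$ and act only along vectors generating copies of the trivial representation of $B$. The universal property turns this path into a homotopy of representations.

In this paper we apply that move with a unilateral shift in place of a unitary. Any representation with a $B$-central unit vector then yields a Toeplitz type module, so that neither reduced words nor conditional expectations are needed. We deduce that the $E$-theory sequences are exact whenever the inclusions are \textit{relatively weakly injective}, that is, remain injective after maximal tensor products (Theorem \ref{positive}). This condition is strictly weaker than the existence of the maps used by Thomsen (Example \ref{strict}), and it is automatic if $B$ has the weak expectation property.

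Our proof leaves two things aside: the inclusions which are not relatively weakly injective, and the passage from $E$-theory to $KK$-theory. We show that the conjecture breaks down at both places. There are exact $C^*$-algebras for which the sequences fail in $E$-theory and in $KK$-theory (Theorem \ref{counterE}). There are also type I algebras for which they fail in $KK$-theory (Theorem \ref{counterKK}). In the second example $P$ is not $KK$-equivalent to any nuclear $C^*$-algebra, so the class of algebras satisfying the universal coefficient theorem is not stable under amalgamated free products. In both examples no choice of connecting maps makes either sequence exact for all $D$.

The obstructions come from property (T). The first example rests on a theorem of Skandalis \cite{Sk88}. The second one uses the non-liftable asymptotic representations found by Ioana, Spaas and Wiersma \cite{ISW20}, together with a counting of ranks in the manner of Wassermann \cite{Wa91} and of Higson, Lafforgue and Skandalis \cite{HLS02}.

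Section 2 collects the facts we need on bivariant theories and on relative weak injectivity. Section 3 describes the maximal HNN extension as a quotient of an algebra generated by a contraction. The exact sequences in $E$-theory are established in section 4, and the two counterexamples occupy sections 5 and 6.

\section{Preliminaries}

Unless the contrary is clear from the context, $C^*$-algebras are separable and Hilbert modules are countably generated. We write $\ot$ and $\otm$ for the minimal and maximal tensor products, and ucp for unital completely positive. If $\cE$ is a Hilbert $D$-module and $I$ is an ideal of $D$, then $\cE I$ is a Hilbert $I$-module, and $\cK(\cE I)$ is the kernel of $\cK(\cE)\to\cK(\cE\ot_DD/I)$. In particular it is an ideal of $\cL(\cE)$. Even Kasparov modules are written $(\cE_+,\cE_-,F)$ with $F:\cE_+\to\cE_-$, and Kasparov products are written as compositions.

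We refer to \cite{Bl98} for $KK$-theory and $E$-theory. The latter has six-term exact sequences in both variables for every extension. A homotopy invariant and stable functor to abelian groups factors through $\KK$ if it is split exact, and through $\EE$ if it is half exact. Natural transformations between such functors remain natural on these categories. Thus $K_*(-\otm D)$ factors through $\EE$, while $K_*(-\ot D)$ factors through $\KK$, and through $\EE$ when $D$ is exact.

Amalgamated free products are full, and are taken over unital inclusions $i_k:B\to A_k$. Let $j_k:A_k\to P$ be the canonical maps, and let $\TT$ be $\KK$ or $\EE$. The \textit{Mayer--Vietoris sequences} in $\TT$ are \eqref{cov} and \eqref{contra} with $\TT$ in place of $\KK$. The maps of degree zero are induced by $(i_1,-i_2)$ and $(j_1,j_2)$.

\begin{lemma}\label{test}
Suppose that $i_1$ and $i_2$ are $\TT$-equivalences. If one of the two Mayer--Vietoris sequences in $\TT$ is exact for every $D$, for some choice of connecting maps, then $B\to P$ is a $\TT$-equivalence.
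\end{lemma}

\begin{proof}
In \eqref{cov} the map induced by $(i_1,-i_2)$ is injective, and in \eqref{contra} it is surjective. In either case the connecting maps vanish. Hence $B\to P$ induces an isomorphism on $\TT_*(D,-)$ for all $D$, or on $\TT_*(-,D)$ for all $D$, and we conclude by the Yoneda lemma.
\end{proof}

\begin{definition}
A $*$-homomorphism $\theta:B\to A$ is \textit{relatively weakly injective} if $\theta\ot\id:B\otm D\to A\otm D$ is injective for every $C^*$-algebra $D$, separable or not.
\end{definition}

\begin{theorem}[Lance, see {\cite[Section 3.6]{BO08}}]\label{lance}
A $*$-homomorphism $\theta:B\to A$ is relatively weakly injective if and only if there is a completely positive contraction $\Phi:A\to B^{**}$ with $\Phi\circ\theta=\id_B$. If $B$ has the weak expectation property, every embedding of $B$ is relatively weakly injective.
\end{theorem}

If $A$ and $B$ are unital, such a map $\Phi$ is unital, even when $\theta$ is not. We put $\mathfrak{A}(B)=C_b([0,\infty),B)/C_0([0,\infty),B)$ and we identify $B$ with the classes of constant functions. The argument for the next statement goes back to Kirchberg \cite{Ki93}, \cite{Ki94}.

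\begin{proposition}\label{asymptotic}
Let $A$ and $B$ be unital and let $\theta:B\to A$ be relatively weakly injective. There is a ucp map $\psi:A\to\mathfrak{A}(B)$ such that $\psi\circ\theta=\id_B$.
\end{proposition}

\begin{proof}
Take $\Phi$ as in Theorem \ref{lance} and a surjection $\pi:C^*(\F_\infty)\to A$. Put $\Psi=\Phi\circ\pi$. Add to the GNS module of $\Psi$ the standard Hilbert $B^{**}$-module with the trivial action of $\F_\infty$. By the stabilization theorem, $\Psi$ is then the first diagonal entry of a unital representation $\rho$ of $C^*(\F_\infty)$ in $B^{**}\overline{\ot}\,\mathcal{B}(\ell^2)$. By Kaplansky's theorem, the images of the free generators are strong* limits of unitaries of $B\ot\cK+\C1$. Hence $\Psi$ is a point-weak* limit of ucp maps $C^*(\F_\infty)\to B$.

These maps form a convex set, and $\Psi$ sends the separable algebra $S=\pi^{-1}(\theta(B))$ into $B$. By the Hahn--Banach theorem there are ucp maps $\Psi_n:C^*(\F_\infty)\to B$ such that $\Vert\Psi_n(y)-\Psi(y)\Vert\to0$ for all $y\in S$. Linear interpolation gives a ucp map $C^*(\F_\infty)\to\mathfrak{A}(B)$ which agrees with $\Psi$ on $S$. It vanishes on $\ker\pi\subset S$, so it descends to $A$.
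\end{proof}

\begin{theorem}[Skandalis \cite{Sk88}]\label{skandalis}
Let $\Lambda$ be a torsion-free cocompact lattice in ${\rm Sp}(2,1)$. The quotient map $C^*_{\rm red}(\Lambda)\otm C^*_{\rm red}(\Lambda)\to C^*_{\rm red}(\Lambda)\ot C^*_{\rm red}(\Lambda)$ does not induce an isomorphism on $K_*$.
\end{theorem}

The reason is that the left-right representation on $\ell^2(\Lambda)$ sends the kernel into the compact operators. The Kazhdan projection of the diagonal subgroup lies in this kernel and has a nonzero image, so the kernel has a nonzero $K_0$-group. We also recall that $C^*_{\rm red}(\Lambda)$ is exact \cite{BO08}.

\section{HNN extensions of $C^*$-algebras}

\textbf{The maximal HNN extension}

Let $A$ and $B$ be unital $C^*$-algebras and let $\theta_0,\theta_1:B\to A$ be injective $*$-homomorphisms. As in \cite{Ue08}, we do not ask that the projections $e_k=\theta_k(1)$ be equal to $1$. The case $e_0=e_1=1$ is the one studied in \cite{Fi13}.

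\begin{definition}
The \textit{maximal HNN extension} $P=\HNN(A,B,\theta_0,\theta_1)$ is the universal $C^*$-algebra generated by a unital image of $A$ and an element $u$ such that
$$u^*u=e_0,\qquad uu^*=e_1,\qquad u\theta_0(b)=\theta_1(b)u\quad\text{for all }b\in B.$$
\end{definition}

\begin{example}\label{amalgam}
Let $A=A_1\oplus A_2$, $\theta_0(b)=(i_1(b),0)$ and $\theta_1(b)=(0,i_2(b))$. Comparing universal properties, we find $P\simeq M_2(A_1*_BA_2)$. Here $u$ is a matrix unit, and $A_1$, $A_2$ sit in the two diagonal corners.
\end{example}

\begin{proposition}\label{rwi}
With the notation above:
\begin{enumerate}
\item The map $A\to P$ is injective, also for nonseparable $A$ and $B$.
\item If $\theta_0$ and $\theta_1$ are relatively weakly injective, then so is $\theta_0:B\to P$.
\end{enumerate}
\end{proposition}

\begin{proof}
$1.$ For a representation $\pi$ of $A$, view $\pi\theta_k$ as a representation of $B$ on the range of $\pi(e_k)$. Every representation of $B$ is contained in one of this form. Starting from a faithful $\pi_0$, choose $\pi_{n+1}$ such that $\pi_{n+1}\theta_k$ contains $\pi_n\theta_{1-k}$ for $k=0,1$, and put $\pi=\bigoplus_n\pi_n$. Each of $\pi\theta_0$ and $\pi\theta_1$ is contained in the other, so they are unitarily equivalent. Hence $\pi$ extends to $P$.

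$2.$ It suffices to consider a unital $D$. The two maps $B\otm D\to A\otm D$ are injective, and we let $P_D$ be their maximal HNN extension. Its stable letter commutes with $1\ot D$. So there is a $*$-homomorphism $P\otm D\to P_D$ extending the map $A\otm D\to P_D$, and the latter is injective by $1$. Therefore $A\otm D\to P\otm D$ is injective, and the claim follows.
\end{proof}

\textbf{The index class}

Let $C$ be the universal $C^*$-algebra generated by a unital image of $A$ and a contraction $x=e_1xe_0$ such that $x\theta_0(b)=\theta_1(b)x$ for all $b\in B$. The endomorphisms given by $x\mapsto tx$, $t\in[0,1]$, show that $A\to C$ is a homotopy equivalence. Put
$$d_0=(e_0-x^*x)^{1/2},\qquad d_1=(e_1-xx^*)^{1/2}.$$
Then $d_k$ commutes with $\theta_k(B)$ and $xd_0=d_1x$. If $J$ is the ideal generated by $d_0$ and $d_1$, sending $x$ to $u$ gives an extension
\begin{equation}\label{ext}
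0\to J\to C\to P\to0.
\end{equation}

\begin{definition}
The \textit{index class} $\alpha\in\KK(B,J)$ is the class of $(e_0J,e_1J,x)$, where $B$ acts on $e_kJ$ through $\theta_k$.
\end{definition}

The matrix $W=\left(\begin{smallmatrix}x&-d_1\\ d_0&x^*\end{smallmatrix}\right)$ is a partial isometry from $e_0\oplus e_1$ to $e_1\oplus e_0$, and $\alpha$ is also the class of the quasi-homomorphism
$$b\mapsto\big(W(\theta_0(b)\oplus0)W^*,\ \theta_1(b)\oplus0\big).$$
This formula has two consequences. First, the image of $\alpha$ in $\KK(B,C)$ is $[\theta_0]-[\theta_1]$. Second, $\alpha$ is defined for any data $(B,C,J,\theta_0,\theta_1,x)$ in which $x$ satisfies the above relations and $d_0,d_1\in J$, and it is natural for $*$-homomorphisms of such data.

\section{Exact sequences in $E$-theory}

We now establish our positive result.

\begin{theorem}\label{positive}
Suppose that $\theta_0,\theta_1:B\to A$ are relatively weakly injective and let $P$ be their maximal HNN extension. For every $D$ there are exact sequences, natural in $D$,
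\begin{gather*}
\cdots\to\EE_n(D,B)\xrightarrow{\theta_{0*}-\theta_{1*}}\EE_n(D,A)\to\EE_n(D,P)\to\EE_{n-1}(D,B)\to\cdots,\\
\cdots\to\EE_n(P,D)\to\EE_n(A,D)\xrightarrow{\theta_0^*-\theta_1^*}\EE_n(B,D)\to\EE_{n-1}(P,D)\to\cdots,
\end{gather*}
in which the unlabelled maps of degree zero are induced by the inclusion $A\subset P$.
\end{theorem}

\begin{proof}
In view of the exact sequences of \eqref{ext}, it suffices to prove that $\alpha$ is invertible in $E$-theory.

By Propositions \ref{rwi} and \ref{asymptotic} there is a ucp map $\psi:P\to\mathfrak{A}(B)$ with $\psi\circ\theta_0=\id_B$. Let $B'$ be the $C^*$-algebra generated by $\psi(P)$, and let $\widetilde B$ be its preimage in $C_b([0,\infty),B)$. Let $\widetilde C\subset C_b([0,\infty),C)$ be generated by the constant functions, by $C_0([0,\infty),C)$ and by $\theta_0(\widetilde B)\cup\theta_1(\widetilde B)$. Let $\widetilde J$ be the ideal of $J$-valued functions in $\widetilde C$. Denote by $C'$ and $J'$ the images of $\widetilde C$ and $\widetilde J$ in $\mathfrak{A}(C)$. All these algebras are separable. The constant function $x$ defines index classes
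$$\widetilde\alpha\in\KK(\widetilde B,\widetilde J)\quad\text{and}\quad\alpha'\in\KK(B',J').$$

Let $Z$ be $B$ or $J$. The kernel $C_0([0,\infty),Z)$ of the quotient map $q_Z:\widetilde Z\to Z'$ is contractible, so $q_Z$ is an $E$-equivalence. Put $r_Z=[{\rm ev}_0]\circ[q_Z]^{-1}\in\EE(Z',Z)$, and let $\iota_Z:Z\to Z'$ be the inclusion. Using the constant lift of $\iota_Z$, and the naturality of the index class with respect to ${\rm ev}_0$ and to the quotient maps, we get
\begin{equation}\label{retract}
r_Z\circ[\iota_Z]=1_Z\quad\text{and}\quad\alpha\circ r_B=r_J\circ\alpha'.
\end{equation}

The first lemma is the twist of the stable letter announced in the introduction.

\begin{lemma}\label{twist}
For $k=0,1$ there are a Hilbert $B'$-module $\cH_k$, a unital representation $\sigma_k:C\to\cL(\cH_k)$ and a vector $\Omega_k\in\cH_k$ with the following properties.
\begin{enumerate}
\item $\langle\Omega_k,\Omega_k\rangle=1$ and $\sigma_k(\theta_k(b))\Omega_k=\Omega_kb$ for all $b\in B$.
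\item $\sigma_k(d_k)$ is the projection onto $\Omega_kB'$, and $\sigma_k(d_{1-k})=0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $(\mathcal{G},\Omega)$ be the GNS construction of $\psi:P\to B'$. Since $\psi\circ\theta_0=\id_B$, expanding the inner product of $\theta_0(b)\Omega-\Omega b$ with itself shows that $\theta_0(b)\Omega=\Omega b$ for $b\in B$. So the projection $e$ onto $\Omega B'$ commutes with $\theta_0(B)$, and $e\leq e_0$.

Put $\cH_0=\cH_1=\mathcal{G}\ot\ell^2(\N)$, with $P$ acting on the first leg. Let $S$ be the unilateral shift and define
$$v=(e_0-e)\ot1+e\ot S.$$
The operator $v$ commutes with $\theta_0(B)$. Moreover $v^*v=e_0$, and $e_0-vv^*$ is the projection onto $(\Omega\ot\delta_0)B'$. By the universal property of $C$, the action of $A$ extends to representations $\sigma_0$ and $\sigma_1$ such that
$$\sigma_0(x)=uv^*\quad\text{and}\quad\sigma_1(x)=uv.$$
The vectors $\Omega_0=\Omega\ot\delta_0$ and $\Omega_1=u\Omega\ot\delta_0$ satisfy $1$ and $2$.
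\end{proof}

By assertion $2$ we have $\sigma_0(J)\subset\cK(\cH_0)$. So $\sigma_0$ defines a class $\beta\in\KK(J,B')$.

\begin{lemma}\label{left}
One has $\beta\circ\alpha=[\iota_B]$.
\end{lemma}

\begin{proof}
The product is represented by $(e_0\cH,e_1\cH,\sigma_0(x))$, where $\cH$ is the closed span of $\sigma_0(J)\cH_0$. This submodule is $C$-invariant and contains $\Omega_0$. The operator $\sigma_0(x):e_0\cH\to e_1\cH$ is a coisometry which intertwines the actions of $B$, and its kernel is $\Omega_0B'$. So the cycle is the sum of a degenerate one and of the one given by $\iota_B$.
\end{proof}

For the other product we glue the two modules of Lemma \ref{twist} along their defects. For $k,l\in\{0,1\}$, consider the Hilbert $C'$-module $\cF_{kl}=\cH_k\ot_{\theta_l}e_lC'$, with $A$ acting on the first leg. Put $X_{kl}=\sigma_k(x)\ot1$ and
$$T_{kl}:e_lC'\to\cF_{kl},\qquad T_{kl}\xi=\Omega_k\ot\xi.$$
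Each $T_{kl}$ is a compact isometry and satisfies $\theta_k(b)T_{kl}=T_{kl}\theta_l(b)$ for $b\in B$. By Lemma \ref{twist},
\begin{equation}\label{ports}
\begin{aligned}
X_{0l}^*X_{0l}&=e_0-T_{0l}T_{0l}^*,&\qquad X_{0l}X_{0l}^*&=e_1,\\
X_{1l}^*X_{1l}&=e_0,&X_{1l}X_{1l}^*&=e_1-T_{1l}T_{1l}^*.
\end{aligned}
\end{equation}
For $t\in[0,1]$ we may therefore extend the actions of $A$ to representations $\rho_t$ of $C$ on $\cE_+=\cF_{01}\oplus\cF_{10}$ and $\omega_t$ of $C$ on $\cE_-=\cF_{00}\oplus\cF_{10}$, by
$$\rho_t(x)=\begin{pmatrix}X_{01}&0\\ t\,T_{10}x^*T_{01}^*&X_{10}\end{pmatrix},\qquad
\omega_t(x)=\begin{pmatrix}X_{00}&0\\ t\,T_{10}T_{00}^*&X_{10}\end{pmatrix}.$$
The images of $d_0^2$ and $d_1^2$ are compact by \eqref{ports}, so $\rho_t(J)$ and $\omega_t(J)$ consist of compact operators. For $t=1$ we have $\omega_1(J)=0$ and $\rho_1(J)\subset\cK(\cE_+J')$. Let $[\rho_1]\in\KK(J,J')$ be the class of the restriction of $\rho_1$ to $J$.

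\begin{lemma}\label{right}
In $\KK(J,J')$ one has:
\begin{enumerate}
\item $[\iota_J]+[\rho_1]=0$.
\item $[\rho_1]=-\alpha'\circ\beta$.
\end{enumerate}
\end{lemma}

\begin{proof}
$1.$ On $\cE=C'\oplus\cF_{01}\oplus\cF_{10}$ define, for $t\in[0,1]$,
$$X_t=\begin{pmatrix}x&-t\,d_1T_{01}^*&0\\ 0&X_{01}&0\\ t\,T_{10}d_0&T_{10}x^*T_{01}^*&X_{10}\end{pmatrix}.$$
We have $X_t=e_1X_te_0$ and $X_t\theta_0(b)=\theta_1(b)X_t$ for $b\in B$. From \eqref{ports} and $xd_0=d_1x$ we obtain
\begin{align*}
e_0-X_t^*X_t&=(1-t^2)\,\big(d_0^2\oplus T_{01}d_1^2T_{01}^*\oplus0\big),\\
e_1-X_tX_t^*&=(1-t^2)\,\big(d_1^2\oplus0\oplus T_{10}d_0^2T_{10}^*\big).
\end{align*}
These operators are positive and belong to $\cK(\cE J')$. So $x\mapsto X_t$ defines a point-norm continuous path of representations $\pi_t$ of $C$ with $\pi_t(J)\subset\cK(\cE J')$. On $J$ we have $\pi_0=\iota_J\oplus\rho_1$ and $\pi_1=0$.

$2.$ Let $G=(1\ot x^*)\oplus1:\cE_+\to\cE_-$. It commutes with $A$. Since $T_{00}^*(1\ot x^*)=x^*T_{01}^*$, we also have $G\rho_t(x)=\omega_t(x)G$. After tensoring with $C'/J'$, the operator $G$ becomes a unitary, which then intertwines $\rho_t$ and $\omega_t$. Hence, for $j\in J$, the operators
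$$G\rho_t(j)-\omega_t(j)G,\qquad(G^*G-1)\rho_t(j),\qquad(GG^*-1)\omega_t(j)$$
are compact over $C'$ and vanish over $C'/J'$. They are thus compact over $J'$, and they depend norm continuously on $t$. So $(\cE_+J',\cE_-J',G)$, with the actions $\rho_t$ and $\omega_t$, is a homotopy of Kasparov $(J,J')$-modules.

At $t=1$ the algebra $J$ acts compactly on $\cE_+J'$ and by zero on $\cE_-J'$, so the class is $[\rho_1]$. At $t=0$ the cycle is the sum of the degenerate cycle $(\cF_{10}J',\cF_{10}J',1)$ and of
$$(\cH_0\ot_{\theta_1}e_1J',\ \cH_0\ot_{\theta_0}e_0J',\ 1\ot x^*).$$
The latter is the opposite of $(\cH_0\ot_{\theta_0}e_0J',\cH_0\ot_{\theta_1}e_1J',1\ot x)$. This last cycle represents $\alpha'\circ\beta$, because $1\ot x$ is a connection for $x$ and the operator of $\beta$ is zero.
\end{proof}

\textit{Conclusion of the proof of Theorem \ref{positive}.} By Lemmas \ref{left} and \ref{right} we have $\beta\circ\alpha=[\iota_B]$ and $\alpha'\circ\beta=[\iota_J]$. Together with \eqref{retract}, this gives
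$$(r_B\circ\beta)\circ\alpha=1_B\quad\text{and}\quad\alpha\circ(r_B\circ\beta)=r_J\circ\alpha'\circ\beta=1_J.$$
So $\alpha$ is an $E$-equivalence.
\end{proof}

Example \ref{amalgam} and Theorem \ref{lance} now give the case of amalgamated free products.

\begin{corollary}\label{positiveamalgam}
If the inclusions $B\subset A_1$ and $B\subset A_2$ are relatively weakly injective, both Mayer--Vietoris sequences in $E$-theory are exact for every $D$. This applies to all $A_1$ and $A_2$ when $B$ has the weak expectation property.
\end{corollary}

\section{A counterexample in $E$-theory}

The hypothesis of Corollary \ref{positiveamalgam} cannot be removed.

\begin{theorem}\label{counterE}
There are unital inclusions $B\subset A_1$ and $B\subset A_2$ of separable exact $C^*$-algebras which are $KK$-equivalences, and for which $B\to A_1*_BA_2$ is not an $E$-equivalence. Consequently each of the two Mayer--Vietoris sequences fails for some $D$, both in $KK$-theory and in $E$-theory.
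\end{theorem}

\begin{proof}
Let $R=C^*_{\rm red}(\Lambda)$, with $\Lambda$ as in Theorem \ref{skandalis}. Since $R$ is exact, it embeds unitally in $\cO_2$ \cite{KP00}. Choose also a unital embedding $C([0,1])\subset\cO_\infty$, and define
$$B=R\ot C([0,1]),\qquad A_1=\{f\in C([0,1],\cO_2):f(0)\in R\},\qquad A_2=R\ot\cO_\infty.$$
These algebras are exact. The inclusions $R\subset B$ and $R\subset A_1$ by constant functions are homotopy equivalences. The inclusion $R\subset A_2$ is a $KK$-equivalence, since $\C\subset\cO_\infty$ is one. So $B\subset A_1$ and $B\subset A_2$ are $KK$-equivalences. Put $P=A_1*_BA_2$ and $D=R$.

\begin{lemma}\label{factor}
The map $R\otm D\to P\otm D$ factors through $R\ot D$.
\end{lemma}

\begin{proof}
Let $y$ be in the kernel of $R\otm D\to R\ot D$, and let $\overline y$ be its image in $P\otm D$. Take a nonzero $h\in C_0((0,1])$. The product $\overline yh$ is the image of $y\ot h\in C_0((0,1],R)\otm D$. The inclusion of $C_0((0,1],R)$ in $A_1$ factors through $C_0((0,1],\cO_2)$, and $y$ vanishes in $\cO_2\otm D=\cO_2\ot D$. Hence $\overline yh=0$.

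On the other hand, $\overline y$ commutes with the copy of $\cO_\infty$ in $A_2$. So $\{c\in\cO_\infty:\overline yc=0\}$ is a closed two-sided ideal, and it contains $h$. As $\cO_\infty$ is simple, this ideal contains $1$, which means that $\overline y=0$.
\end{proof}

\textit{Conclusion of the proof of Theorem \ref{counterE}.} Lemma \ref{factor} provides maps
$$R\otm D\xrightarrow{\ \mu\ }R\ot D\xrightarrow{\ \nu\ }P\otm D\xrightarrow{\ \mu'\ }P\ot D,$$
where $\nu\mu$ and $\mu'\nu$ are induced by the inclusion $R\subset P$. Suppose that $B\to P$ is an $E$-equivalence. Then so is $R\to P$. As $D$ is exact, both $\nu\mu$ and $\mu'\nu$ induce isomorphisms on $K_*$. So $\nu_*$ is bijective, and therefore $\mu_*$ is bijective. This contradicts Theorem \ref{skandalis}. The last assertion follows from Lemma \ref{test}, since a $KK$-equivalence is an $E$-equivalence.
\end{proof}

\begin{remark}
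In this example $B\subset A_2$ is relatively weakly injective, because $C([0,1])$ and $\cO_\infty$ are nuclear. So it is not enough to impose the hypothesis of Corollary \ref{positiveamalgam} on one side. We do not know whether the $E$-theory sequences fail, for suitable $A_1$ and $A_2$, over every $B$ without the weak expectation property.
\end{remark}

\section{A counterexample in $KK$-theory}

When $B$ is nuclear, the sequences are exact in $E$-theory. In $KK$-theory, even nuclearity of all three algebras is not sufficient.

\begin{theorem}\label{counterKK}
There are unital inclusions $B\subset A_1$ and $B\subset A_2$ of separable type {\rm I} $C^*$-algebras which are $KK$-equivalences, and for which $A_1*_BA_2$ is not $KK$-equivalent to any nuclear $C^*$-algebra. Consequently $A_1*_BA_2$ does not satisfy the universal coefficient theorem, and each of \eqref{cov} and \eqref{contra} fails for some $D$.
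\end{theorem}

\begin{proof}
Let $N$ be the integer Heisenberg group, with generators $g,h$ and central commutator $z=[g,h]$. Let the free group $\F_2=\langle\gamma_1,\gamma_2\rangle$ act on $N$ by
$$\gamma_1:(g,h)\mapsto(h,g^{-1}),\qquad\gamma_2:(g,h)\mapsto(h,g^{-1}h).$$
Both automorphisms fix $z$. On $N/\langle z\rangle=\Z^2$ they induce matrices of orders $4$ and $6$ which generate ${\rm SL}_2(\Z)$. Put
$$\widetilde\Gamma=N\rtimes\F_2,\qquad\Gamma=\widetilde\Gamma/\langle z\rangle=\Z^2\rtimes\F_2,\qquad\Sigma=\{g,h,\gamma_1,\gamma_2\}.$$
Then $\Gamma=\Gamma_1*_{\Gamma_0}\Gamma_2$, where $\Gamma_0=\Z^2$ and $\Gamma_k=\Z^2\rtimes\langle\gamma_k\rangle$ are virtually abelian. For a unitary representation $\rho$ of $\widetilde\Gamma$, write $\Delta_\rho=\sum_{s\in\Sigma}(2-\rho(s)-\rho(s)^*)$, and let $p_\rho$ be the projection onto the $N$-invariant vectors. The argument for the following lemma comes from \cite{NPS07}.

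\begin{lemma}\label{gap}
There is $\kappa>0$ such that $\Delta_\rho\geq\kappa(1-p_\rho)$ whenever $\rho(z)$ is a scalar.
\end{lemma}

\begin{proof}
The group $\F_2$ has a subgroup which maps isomorphically onto a free subgroup of finite index of ${\rm SL}_2(\Z)$. So the pair $(\Gamma,\Z^2)$ has relative property (T) \cite{Bu91}. As $\Z^2$ is normal and $\Sigma$ generates $\Gamma$, there is $\varepsilon>0$ such that $\Delta_\rho\geq\varepsilon(1-p_\rho)$ whenever $\rho(z)=1$. We take $\kappa=\varepsilon/16$.

Let $\rho(z)$ be a scalar different from $1$, and suppose that $\langle\xi,\Delta_\rho\xi\rangle<\kappa$ for a unit vector $\xi$. Conjugation by $\rho$ is a representation of $\Gamma$ on the Hilbert--Schmidt operators. The projection $Y_0$ onto $\C\xi$ satisfies $\Vert\rho(s)Y_0\rho(s)^*-Y_0\Vert_2^2\leq2\Vert\rho(s)\xi-\xi\Vert^2$. Let $Y$ be its orthogonal projection onto the Hilbert--Schmidt operators commuting with $\rho(N)$. Then $Y$ is self-adjoint and $\Vert Y-Y_0\Vert_2^2<2\kappa/\varepsilon<1/4$. So the spectral projection of $Y$ for $(1/2,\infty)$ has rank one. Its range is a line invariant under $N$, on which the commutator $z$ acts trivially. This is a contradiction.
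\end{proof}

From now on $n$ and $m$ range over the odd integers $\geq3$. Up to equivalence, $N$ has a unique irreducible representation in which $z=e^{2\pi i/n}$ and $g^n=h^n=1$, and its dimension is $n$. Since $n$ is odd, we also have $(g^{-1}h)^n=1$ in this representation. So its class is fixed by $\gamma_1$ and $\gamma_2$. As $\F_2$ is free, it extends to a representation $\pi_n$ of $\widetilde\Gamma$ on $\C^n$.

Put $\pi=(\pi_n)_n$, $I=\bigoplus_nM_n(\C)$, $Q=C^*_{\max}(\Gamma)$ and $Q_k=C^*_{\max}(\Gamma_k)\subset Q$. Because $\pi(z)-1\in I$, the representation $\pi$ induces a $*$-homomorphism $\dot\pi:Q\to\prod_nM_n(\C)/I$. Define
$$L=\Big\{(a,y)\in\prod_nM_n(\C)\oplus Q\ :\ a+I=\dot\pi(y)\Big\},$$
and let $q:L\to Q$ be the second projection, whose kernel is $I$. Our algebras are
\begin{align*}
P&=\{(l,f)\in L\oplus C([0,1],Q)\ :\ f(0)=q(l),\ f(1)\in\C1\},\\
A_k&=\{(l,f)\in P\ :\ f([0,1])\subset Q_k\}\quad(k=0,1,2),\qquad B=A_0.
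\end{align*}
They all contain $I$ as the ideal of pairs with $f=0$. We write $I^+=I+\C1$.

\begin{lemma}\label{algebras}
These algebras have the following properties.
\begin{enumerate}
\item Each $A_k$ is of type {\rm I}, and $I^+\subset A_k$ is a $KK$-equivalence.
\item The inclusion $I^+\subset P$ is an $E$-equivalence.
\item The canonical map $A_1*_BA_2\to P$ is an isomorphism.
\end{enumerate}
\end{lemma}

\begin{proof}
$1.$ The algebra $A_k$ is the unitization of an extension of the cone $C_0([0,1),Q_k)$ by $I$. This cone is subhomogeneous, so $A_k$ is of type I and the extension is semisplit. As the cone is contractible, the claim follows.

$2.$ In the same way, $P$ is the unitization of an extension of $C_0([0,1),Q)$ by $I$, and $E$-theory is half exact for all extensions.

$3.$ The image of $I\subset B$ in $A_1*_BA_2$ is an ideal, since $I$ is an ideal of both $A_1$ and $A_2$. It maps isomorphically onto $I\subset P$. It remains to see that
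$$(A_1/I)*_{B/I}(A_2/I)\to P/I=\{f\in C([0,1],Q):f(1)\in\C1\}$$
is an isomorphism. This map is onto, because $Q_1$ and $Q_2$ generate $Q$. The subalgebra $C([0,1])$ is central in the left hand side, so an irreducible representation restricts on it to the evaluation at some point $t$. The representation then factors through $Q_1*_{Q_0}Q_2=Q$ if $t<1$, and through $\C$ if $t=1$. In both cases it factors through $P/I$, which proves injectivity.
\end{proof}

Let $\overline\pi$ be the complex conjugate of $\pi$, and let $D\subset\prod_mM_m(\C)$ be the $C^*$-algebra generated by $\overline\pi(\widetilde\Gamma)$. For $s\in\widetilde\Gamma$ with image $\dot s\in\Gamma$, put $w_s=(\pi(s),\dot s)\in L$. Let $\Delta\in L\odot D$ be the element $\Delta_\rho$ for $\rho(s)=w_s\ot\overline\pi(s)$.

\begin{lemma}\label{ghost}
The spectrum of $\Delta$ in $L\ot D$ is contained in $\{0\}\cup[\kappa,\infty)$. Let $p$ be the spectral projection for $\{0\}$. Its component in $M_n(\C)\ot M_m(\C)$ has rank one if $n=m$ and is zero otherwise. Moreover $(q\ot\id)(\Delta)\geq\kappa$.
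\end{lemma}

\begin{proof}
Let $\pi_\infty$ be a faithful representation of $Q$. The algebra $L\ot D$ is faithfully represented on the direct sum of the spaces of the representations $\pi_n\ot\overline\pi_m$ and $\pi_\infty\ot\overline\pi_m$ of $\widetilde\Gamma$. In each of them $z$ is a scalar, and this scalar equals $1$ only for $\pi_n\ot\overline\pi_n$. In that case the $N$-invariant vectors form a line, by Schur's lemma, and this line is fixed by $\widetilde\Gamma$. Now apply Lemma \ref{gap}.
\end{proof}

\textit{Conclusion of the proof of Theorem \ref{counterKK}.} Consider the element
$$\widetilde\Delta=\big(\Delta,\ t\mapsto(1-t)(q\ot\id)(\Delta)+t\kappa\big)\in P\odot D.$$
By Lemma \ref{ghost}, its spectrum in $P\ot D$ is contained in $\{0\}\cup[\kappa,\infty)$, and its spectral projection for $\{0\}$ is $\widetilde p=(p,0)$. Let ${\rm rk}_n:K_0(P\ot D)\to\Z$ be induced by the component in $M_n(\C)\ot M_n(\C)$. Then ${\rm rk}_n[\widetilde p]=1$ for all $n$.

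Suppose that $[\widetilde p]$ comes from $K_0(I^+\ot D)=K_0(I\ot D)\oplus K_0(D)$. Evaluation at $t=1$ shows that the component in $K_0(D)$ is zero. But a class of $K_0(I\ot D)=\bigoplus_nK_0(M_n(\C)\ot D)$ is killed by all but finitely many ${\rm rk}_n$. So $[\widetilde p]$ does not come from $K_0(I^+\ot D)$.

By assertion $2$ of Lemma \ref{algebras}, the map $K_0(I^+\ot D)\to K_0(P\otm D)$ is bijective. Hence
$$K_0(P\otm D)\to K_0(P\ot D)$$
is not surjective. The corresponding map is bijective for a nuclear algebra, and so for any algebra $KK$-equivalent to a nuclear one. Thus $P$ is not $KK$-equivalent to a nuclear algebra. An algebra satisfying the universal coefficient theorem is $KK$-equivalent to a commutative one \cite{Bl98}, so $P$ does not satisfy it. The remaining assertions follow from Lemmas \ref{algebras} and \ref{test}.
\end{proof}

The same construction shows that Theorem \ref{positive} covers inclusions which admit no approximate completely positive retractions.

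\begin{example}\label{strict}
Let ${\rm tr}$ be the normalized trace on matrices, and write $l_n$ for the $n$-th component of $l\in L$. The sequences $({\rm tr}(l_n))_n$, $l\in L$, form a separable subspace of $\ell^\infty$. So there is a sequence $\chi=(\chi_n)$ of zeros and ones at distance at least $1/2$ from this subspace. Define
$$A=\Big\{(a,y_0,y_1)\in\prod_nM_n(\C)\oplus Q\oplus Q\ :\ a+I=(1-\chi)\dot\pi(y_0)+\chi\dot\pi(y_1)\Big\},$$
and embed $L$ in $A$ by $(a,y)\mapsto(a,y,y)$. Since $A^{**}=I^{**}\oplus Q^{**}\oplus Q^{**}$ projects onto $L^{**}=I^{**}\oplus Q^{**}$, this inclusion is relatively weakly injective.

Let $\Phi:A\to L$ be ucp, with $\Vert\Phi(w_s)-w_s\Vert\leq\delta$ for $s\in\Sigma$. The formula $\varphi_n(a\ot\overline b)={\rm tr}(\Phi(a)_nb^*)$ defines a state on $A\ot M_n(\C)$. Let $\Delta_n$ and $p_n$ be the images of $\Delta$ and $p$ in $L\ot M_n(\C)$. We have $\varphi_n(\Delta_n)\leq8\delta$, so $\varphi_n(1-p_n)\leq8\delta/\kappa$. By Lemma \ref{ghost}, the central projection $c=(\chi,0,1)\in A$ satisfies $(c\ot1)p_n=\chi_np_n$. Therefore
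$$|{\rm tr}(\Phi(c)_n)-\chi_n|\leq8\delta/\kappa\quad\text{for all }n,$$
which forces $\delta\geq\kappa/16$. Completely positive contractions $A\to L$ converging to the identity on $L$ could be perturbed to unital ones, so no such maps exist.
\end{example}

\begin{thebibliography}{HLS02}

\bibitem[Bl98]{Bl98} B. Blackadar, \textit{$K$-theory for operator algebras}, second edition, Cambridge University Press, 1998.

\bibitem[BO08]{BO08} N. P. Brown and N. Ozawa, \textit{$C^*$-algebras and finite-dimensional approximations}, Grad. Stud. Math. 88, Amer. Math. Soc., 2008.

\bibitem[Bu91]{Bu91} M. Burger, Kazhdan constants for ${\rm SL}(3,\Z)$, \textit{J. Reine Angew. Math.} 413 (1991).

\bibitem[Cu82]{Cu82} J. Cuntz, The $K$-groups for free products of $C^*$-algebras, \textit{Proc. Sympos. Pure Math.} 38, Part 1 (1982).

\bibitem[Fi13]{Fi13} P. Fima, $K$-amenability of HNN extensions of amenable discrete quantum groups, \textit{J. Funct. Anal.} 265 (2013).

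\bibitem[FG18]{FG18} P. Fima and E. Germain, The $KK$-theory of fundamental $C^*$-algebras, \textit{Trans. Amer. Math. Soc.} 370 (2018).

\bibitem[FG20]{FG20} P. Fima and E. Germain, The $KK$-theory of amalgamated free products, \textit{Adv. Math.} 369 (2020), arXiv:1510.02418.

\bibitem[Ge97a]{Ge97a} E. Germain, $KK$-theory of the full free product of unital $C^*$-algebras, \textit{J. Reine Angew. Math.} 485 (1997).

\bibitem[Ge97b]{Ge97b} E. Germain, Amalgamated free product $C^*$-algebras and $KK$-theory, in \textit{Free probability theory}, Fields Inst. Commun. 12 (1997).

\bibitem[Ha15]{Ha15} K. Hasegawa, $KK$-equivalence for amalgamated free product $C^*$-algebras, arXiv:1510.02061.

\bibitem[HLS02]{HLS02} N. Higson, V. Lafforgue and G. Skandalis, Counterexamples to the Baum--Connes conjecture, \textit{Geom. Funct. Anal.} 12 (2002).

\bibitem[ISW20]{ISW20} A. Ioana, P. Spaas and M. Wiersma, Cohomological obstructions to lifting properties for full $C^*$-algebras of property (T) groups, \textit{Geom. Funct. Anal.} 30 (2020).

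\bibitem[JV84]{JV84} P. Julg and A. Valette, $K$-theoretic amenability for ${\rm SL}_2(\mathbb{Q}_p)$, and the action on the associated tree, \textit{J. Funct. Anal.} 58 (1984).

\bibitem[Ki93]{Ki93} E. Kirchberg, On non-semisplit extensions, tensor products and exactness of group $C^*$-algebras, \textit{Invent. Math.} 112 (1993).

\bibitem[Ki94]{Ki94} E. Kirchberg, Commutants of unitaries in UHF algebras and functorial properties of exactness, \textit{J. Reine Angew. Math.} 452 (1994).

\bibitem[KP00]{KP00} E. Kirchberg and N. C. Phillips, Embedding of exact $C^*$-algebras in the Cuntz algebra $\cO_2$, \textit{J. Reine Angew. Math.} 525 (2000).

\bibitem[NPS07]{NPS07} R. Nicoara, S. Popa and R. Sasyk, On ${\rm II}_1$ factors arising from $2$-cocycles of $w$-rigid groups, \textit{J. Funct. Anal.} 242 (2007).

\bibitem[Pi86]{Pi86} M. Pimsner, $KK$-groups of crossed products by groups acting on trees, \textit{Invent. Math.} 86 (1986).

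\bibitem[Sk88]{Sk88} G. Skandalis, Une notion de nucl\'earit\'e en $K$-th\'eorie (d'apr\`es J. Cuntz), \textit{$K$-Theory} 1 (1988).

\bibitem[Th03]{Th03} K. Thomsen, On the $KK$-theory and the $E$-theory of amalgamated free products of $C^*$-algebras, \textit{J. Funct. Anal.} 201 (2003).

\bibitem[Ue08]{Ue08} Y. Ueda, Remarks on HNN extensions in operator algebras, \textit{Illinois J. Math.} 52 (2008).

\bibitem[Wa91]{Wa91} S. Wassermann, $C^*$-algebras associated with groups with Kazhdan's property T, \textit{Ann. of Math.} 134 (1991).

\end{thebibliography}

\end{document}
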